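\documentclass[aps,prl,preprint,amssymb,amsmath]{revtex4-1}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eop}{\hfill$\square$}
\begin{document}

\title{Infrared bound and Bose condensation for lattice bosons at arbitrary interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ground state of the Bose--Hubbard model on the cubic lattice in $d\geq3$ dimensions is studied with no restriction on the hopping, the repulsion or the density.
We prove an integrated infrared bound for the momentum distribution, uniformly in the volume.
It shows that any condensate sits in the zero mode, and it reduces condensation to an inequality at a single length scale.
Condensation follows at weak coupling for every density, at every coupling for low density, and at all sufficiently strong couplings near every half-integer filling.
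The bound is obtained by folding the lattice along a mirror and does not need reflection positivity.
All results are for zero temperature.
\end{abstract}

\maketitle

\section{Introduction}

Bose condensation (BC) is a statement about one mode in a volume that grows without bound.
For a gas in a periodic box of volume $V$, with annihilation operators $b_p$, put
\begin{equation}
\rho_0=\frac1V\av{b_0^\dag b_0},\qquad
\rho(K)=\frac1V\sum_{|p|\leq K}\av{b_p^\dag b_p}.
\end{equation}
The gas is condensed in the usual sense \cite{PO} if $\rho_0$ stays away from zero as $V\to\infty$.
It is condensed in the generalized sense \cite{BLP} if $\rho(K)$ stays away from zero when first $V\to\infty$ and then $K\to0$.
A generalized condensate can be carried by finitely many modes (type I) or spread over infinitely many (types II and III).
Energy estimates often control $\rho(K)$ at fixed $K$.
The difficulty is to pass to $K=0$.

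We study this problem for the Bose--Hubbard (BH) model \cite{Fisher}, which describes cold atoms in optical lattices \cite{Jaksch}.
Its parameters are the hopping $t$, the on-site repulsion $U$ and the density $\rho$.
The classical tool is the infrared bound \cite{FSS,DLS}, which rests on reflection positivity.
It gives BC for hard-core bosons at half filling \cite{DLS,KLS,ALSSY}, but the argument does not apply at finite $U$ or at other densities.
For the BH model there are rigorous results on infinite-range hopping \cite{BD}, on the Mott phase \cite{FFU}, and on the energy in the dilute \cite{MNW} and large-coordination \cite{FPP} limits.
In the continuum, recent preprints \cite{OAI} prove BC in the thermodynamic limit, in the ground state and at low temperature, by a comparison of paths.
They require a small gas parameter.

Sankovich \cite{San} proposed to derive BC in the BH model at small $U$ from the bound
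\begin{equation}
\label{duh}
(b_p^\dag,b_p)\leq(\beta\omega_p)^{-1},\qquad p\neq0,
\end{equation}
on the Bogolyubov inner product, where $\omega_p$ is the free dispersion.
That paper ends by asking whether (\ref{duh}) holds for all $U$ and $t$.
Its argument for small $U$ uses the sign of a derivative at $U=\mu=0$.
The grand-canonical trace diverges at that point, and the sign of a derivative gives no range of $U$ independent of the volume.
We therefore do not rely on it.

At zero temperature, (\ref{duh}) and the Falk--Bruch inequality \cite{FB} would give $\av{b_p^\dag b_p}\leq\Delta/(4\omega_p)$ with $\Delta=2U\rho-\mu$.
Then $\rho(K)-\rho_0$ would be at most of order $\Delta K^{d-2}/t$.
We prove an estimate of this kind \emph{for all} $t$, $U$ and $\rho$:
\begin{equation}
\label{main}
\rho(K)-\rho_0\leq C\left(A+A^{1/3}\rho_0^{2/3}\right),\qquad
A=\left(\frac\Delta t+K^2\right)K^{d-2}.
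\end{equation}
Here $C$ depends only on the dimension.
We know of no earlier bound of this kind at arbitrary coupling and density.
Although weaker than (\ref{duh}), it settles the passage to $K=0$ in the whole ground-state phase diagram.
In particular, it carries condensation from the weakly interacting gas considered in \cite{San} to arbitrarily large $U/t$.

The proof uses sums and differences of the fields at mirror-image sites.
This device goes back to the correlation inequalities of \cite{MMS}.
Duplicated quantum systems are used in \cite{Miyao,BLU}, and mirror inequalities for the quantum XY model are proved in \cite{Geom}.
Our main step is to show that, in these variables, the current through a mirror dominates the difference of densities across it.
A hole made in the ground state must then spread at least diffusively, whatever the interaction.

Section II defines the model and proves (\ref{main}).
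Section III derives the condensation theorems.
Section IV lists what remains open.

\section{Model and infrared bound}

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$, with $d\geq3$ and $L\geq4$ even, and let $V=L^d$.
For $t,U>0$ the Hamiltonian is
\begin{equation}
H=T+\frac U2\sum_x n_x(n_x-1)-\mu\hat N,\qquad
T=t\sum_{\av{xy}}(a_x-a_y)^\dag(a_x-a_y).
\end{equation}
Here $n_x=a_x^\dag a_x$, $\hat N=\sum_xn_x$, and $\av{xy}$ runs over nearest-neighbor bonds.
With $b_p=V^{-1/2}\sum_xe^{-ipx}a_x$ we have $T=\sum_p\omega_pb_p^\dag b_p$, where
\[
\omega_p=t\epsilon_p,\qquad \epsilon_p=4\sum_{i=1}^d\sin^2\frac{p_i}2 .
\]
We take $p\in(-\pi,\pi]^d$ and $|p|=\max_i|p_i|$, so that $4|p|^2/\pi^2\leq\epsilon_p\leq d|p|^2$.
Constants $C$ depend only on $d$ unless stated otherwise.

Each $N$-particle space is finite dimensional.
By the Perron--Frobenius theorem it contains a unique normalized ground state $\Psi_N$ with positive coefficients in the occupation basis.
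This state is invariant under the lattice symmetries.
We write $E_N$ for its energy at $\mu=0$, and $\Omega$ for the vacuum.

\emph{Folding.}
Suppose that the sites of a graph are split into two halves, exchanged by a bond-preserving involution $x\mapsto x'$.
Suppose also that every bond between the halves has the form $\av{xx'}$.
For $x$ in the first half define Bose operators $u_x,v_x$ by
\begin{equation}
\label{uv}
a_x=\frac{u_x-iv_x}{\sqrt2},\qquad a_{x'}=\frac{u_x+iv_x}{\sqrt2}.
\end{equation}
A bond $\av{xy}$ in the first half and its image together contribute
$t(u_x-u_y)^\dag(u_x-u_y)+t(v_x-v_y)^\dag(v_x-v_y)$ to $H$.
A bond $\av{xx'}$ contributes $2t\,v_x^\dag v_x$.
The interaction at $x$ and $x'$ is
\[
\frac U4(u_x^2-v_x^2)^\dag(u_x^2-v_x^2)+U\,u_x^\dag u_x\,v_x^\dag v_x .
\]
So all off-diagonal matrix elements of $H$ in the occupation basis of $u$ and $v$ are nonpositive.
Let $\mathcal C$ be the cone of vectors with nonnegative coefficients in this basis.
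It is preserved by $e^{-\tau H}$, $\tau\geq0$, and by $u_x,v_x,u_x^\dag,v_x^\dag$.
We write $\alpha_+=\sum_xu_x^\dag$ and $\alpha_-=\sum_xv_x^\dag$.

First apply this to two disjoint copies of $\Lambda$, at $\mu=0$, and consider
\[
\Phi_\pm=(\alpha_+^2+\alpha_-^2)^{N-1}(\alpha_+^2\pm\alpha_-^2)\,\Omega .
\]
The coefficients of $\Phi_-$ are bounded in modulus by those of $\Phi_+$, so
$\av{\Phi_-,e^{-\tau H}\Phi_-}\leq\av{\Phi_+,e^{-\tau H}\Phi_+}$.
The operators $\alpha_+\pm i\alpha_-$ create zero-momentum particles in the two copies.
Hence $\Phi_+$ has $N$ particles in each copy, while $\Phi_-$ has nonzero overlap with $\Psi_{N+1}\otimes\Psi_{N-1}$.
Letting $\tau\to\infty$ gives $E_{N+1}+E_{N-1}\geq2E_N$.

From now on fix $N\geq1$, put $\Psi=\Psi_N$ and $\rho=N/V$, and let $\av{\cdot}$ be the expectation in $\Psi$.
Choose any $\mu\in[E_N-E_{N-1},E_{N+1}-E_N]$.
By the convexity just proved, $\mu\geq E_1-E_0=0$, and $\Psi$ is a ground state of $H$ on the whole Fock space.
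Thus the canonical and grand-canonical ground states are treated together.
We add a constant to $H$ so that $H\geq0$ and $H\Psi=0$.
For any operator $B$ we then have
\begin{equation}
\label{dc}
\av{B\Psi,HB\Psi}+\av{B^\dag\Psi,HB^\dag\Psi}=\av{[B^\dag,[H,B]]}.
\end{equation}
For $B=b_p$ the right side equals
\begin{equation}
\label{cp}
c_p=\omega_p+\Delta,\qquad \Delta=2U\rho-\mu .
\end{equation}
In particular $0\leq\Delta\leq2U\rho$.

\emph{Spreading of a hole.}
Define
\[
G_p(\tau)=\av{b_p\Psi,e^{-\tau H}b_p\Psi},\qquad
G(x,\tau)=\av{a_x\Psi,e^{-\tau H}a_0\Psi}=\frac1V\sum_pG_p(\tau)\cos(p\cdot x),
\]
and $g(\tau)=G(0,\tau)$.
Note that $0\leq G_p(\tau)\leq G_p(0)=\av{b_p^\dag b_p}$ and $|G(x,\tau)|\leq g(\tau)$.

\begin{lemma}
\label{lip}
For every $\tau>0$, every odd $r>0$ and every lattice unit vector $e_i$,
\begin{equation}
\label{lipeq}
g(\tau)-G(re_i,\tau)\leq\frac{2r}{\sqrt{t\tau}}\,g(\tau).
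\end{equation}
\end{lemma}

\emph{Proof.}
Take $i=1$ and write $g=g(\tau)$.
For $m\in\mathbb Z$ let $\Lambda_m=\{x:m-L/2<x_1\leq m\}$, with $x_1$ taken modulo $L$, and let
\begin{equation}
Q_m=\sum_{x\in\Lambda_m}n_x-\sum_{x\notin\Lambda_m}n_x,\qquad
F(m)=-\frac1\tau\int_0^\tau\av{a_0\Psi,e^{-(\tau-s)H}Q_me^{-sH}a_0\Psi}\,ds .
\end{equation}
The identity $Q_{m+L/2}=-Q_m$ and the reflection $x_1\mapsto-x_1$ give
\begin{equation}
\label{sym}
F(m+L/2)=-F(m),\qquad F(-m-1)=-F(m).
\end{equation}

Fix $0\leq m<L/2$, so that $0\in\Lambda_m$, and put $r=2m+1$.
Fold $\Lambda$ onto $\Lambda_m$ by the reflection $x_1\mapsto r-x_1$.
Then $\Psi\in\mathcal C$, because $\Psi$ is a positive multiple of $\lim_{s\to\infty}e^{-sH}\alpha_+^N\Omega$.
The reflection commutes with $H$, fixes $\Psi$ and the $u_x$, and changes the sign of the $v_x$.

Let $\partial$ be the union of the two boundary layers $x_1=m$ and $x_1=m+1-L/2$ of $\Lambda_m$.
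By (\ref{uv}), $n_x-n_{x'}=i(v_x^\dag u_x-u_x^\dag v_x)$.
Only the bonds $\av{xx'}$ with $x\in\partial$ fail to commute with $Q_m$.
Also $Q_{m+1}-2Q_m+Q_{m-1}=-2\sum_{x\in\partial}(n_x-n_{x'})$.
Therefore
\begin{equation}
\label{YJD}
Q_m=iY,\qquad[H,Y]=J,\qquad t(Q_{m+1}-2Q_m+Q_{m-1})=iD,
\end{equation}
where
\begin{gather*}
Y=\sum_{x\in\Lambda_m}(v_x^\dag u_x-u_x^\dag v_x),\\
J=2t\sum_{x\in\partial}(u_x^\dag v_x+v_x^\dag u_x),\qquad
D=2t\sum_{x\in\partial}(u_x^\dag v_x-v_x^\dag u_x).
\end{gather*}
The key fact is that $J+D$ and $J-D$ both preserve $\mathcal C$.
Moreover, $Y\Psi$ is an $N$-particle vector orthogonal to $\Psi$, and $HY\Psi=J\Psi$.
Hence
\begin{equation}
\label{Ypos}
Y\Psi=\int_0^\infty e^{-sH}J\Psi\,ds\in\mathcal C .
\end{equation}

Write $u=u_0$, $v=v_0$, and for an operator $X$ put
\[
(X)_s=\av{u\Psi,e^{-(\tau-s)H}Xe^{-sH}v\Psi}.
\]
Then $\frac d{ds}(Y)_s=(J)_s\geq|(D)_s|$.
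We have $Yv=vY-u$, $Yu=uY+v$ and $Y^\dag=-Y$.
Together with (\ref{Ypos}), these relations give
\begin{align*}
(Y)_0&\geq-\av{u\Psi,e^{-\tau H}u\Psi}=-g-G(re_1,\tau),\\
(Y)_\tau&\leq-\av{v\Psi,e^{-\tau H}v\Psi}=-g+G(re_1,\tau).
\end{align*}
It follows that, for $0\leq s\leq\tau$,
\begin{equation}
\label{two}
g-G(re_1,\tau)\leq-(Y)_s\leq2g,\qquad\int_0^\tau|(D)_s|\,ds\leq2g .
\end{equation}

Now insert $a_0=(u-iv)/\sqrt2$ into $F(m)$.
The terms with two $u$'s or two $v$'s vanish, since $Q_m$ is odd under the reflection.
The two mixed terms equal $\frac12(Y)_s$ and $\frac12(Y)_{\tau-s}$.
So $F(m)=-\tau^{-1}\int_0^\tau(Y)_s\,ds$.
The same calculation applies to the last operator in (\ref{YJD}), with $D$ in place of $Y$.
By (\ref{two}),
\begin{equation}
\label{Fb}
0\leq g-G(re_1,\tau)\leq F(m)\leq2g,\qquad
|F(m+1)-2F(m)+F(m-1)|\leq\frac{2g}{t\tau}.
\end{equation}

By (\ref{sym}), the bounds on $|F|$ and on its second difference hold for all $m\in\mathbb Z$.
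We interpolate between them as in Landau's inequality \cite{Landau}.
Expanding $F(m+\ell)-F(m)$ in second differences gives, for each integer $\ell\geq1$,
\[
|F(m+1)-F(m)|\leq\frac{4g}\ell+\frac{(\ell-1)g}{t\tau}.
\]
For $\ell=\lceil2\sqrt{t\tau}\,\rceil$ the right side is at most $4g/\sqrt{t\tau}$.
Hence $2F(m)=F(m)-F(-m-1)\leq4rg/\sqrt{t\tau}$.
With (\ref{Fb}) this proves (\ref{lipeq}) for $r<L$.
Larger $r$ follow by periodicity. \eop

We need the lemma in momentum space.
Let $0<K\leq\pi$ and $M=\lceil\pi/(2K)\rceil$.
The nonnegative function
\[
1-\cos k+\frac2M\sum_{j=1}^M\bigl(1-\cos(2j-1)k\bigr)
\]
is at least $1$ for $K<|k|\leq\pi$.
For $|k|\geq\pi/2$ this is clear from $1-\cos k\geq1$.
Otherwise $|\sum_j\cos(2j-1)k|\leq1/(2|\sin k|)\leq M/2$.
Put $k=p_i$, multiply by $G_p(\tau)/V$, and sum over $p$ and $i$.
Since $1+2M\leq4\pi/K$, Lemma~\ref{lip} gives
\begin{equation}
\label{tail}
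\frac1V\sum_{|p|>K}G_p(\tau)\leq\frac{8\pi d}{K\sqrt{t\tau}}\,g(\tau).
\end{equation}
For $K>\pi$ this is trivially true.

\begin{theorem}
\label{ir}
The bound (\ref{main}) holds for all $t,U>0$, $N\geq1$, even $L\geq4$ and $K>0$, with $C$ depending only on $d$.
\end{theorem}

\emph{Proof.}
Since $1-e^{-\tau H}\leq\tau H$, (\ref{dc}) and (\ref{cp}) show that
\begin{equation}
\label{hyp}
G_p(0)-G_p(\tau)\leq t\tau\,(\kappa+d|p|^2)\qquad\text{for }t\tau\geq K^{-2}
\end{equation}
holds with $\kappa=\Delta/t$.
We prove (\ref{main}) with $A=(\kappa+K^2)K^{d-2}$ for any $\kappa\geq0$ satisfying (\ref{hyp}).

Let $\lambda\geq320\pi d$.
For $j\geq0$ put $K_j=2^{-j}K$, $\lambda_j=2^{j/3}\lambda$ and $t\tau_j=\lambda_j^2/K_j^2$.
By (\ref{tail}), the momenta $|p|>K_j$ carry at most half of $g(\tau_j)$.
Hence $g(\tau_j)\leq2\rho(K)$.

There are at most $K_j^dV$ nonzero momenta with $|p|\leq K_j$.
On the shell $K_{j+1}<|p|\leq K_j$ write $G_p(0)=[G_p(0)-G_p(\tau_j)]+G_p(\tau_j)$.
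Use (\ref{hyp}) for the first part, and (\ref{tail}) at $K_{j+1}$ for the second.
As $d\geq3$, this gives
\begin{align*}
\rho(K_j)-\rho(K_{j+1})
&\leq\lambda_j^2(\kappa+dK_j^2)K_j^{d-2}+\frac{32\pi d}{\lambda_j}\rho(K)\\
&\leq2^{-j/3}\Bigl(d\lambda^2A+\frac{32\pi d}\lambda\rho(K)\Bigr).
\end{align*}
For large $j$ we have $\rho(K_j)=\rho_0$.
Summing over $j$, with $\sum_j2^{-j/3}<5$, we obtain
\[
\rho(K)-\rho_0\leq5d\lambda^2A+\frac{160\pi d}\lambda\rho(K).
\]
Since $160\pi d/\lambda\leq1/2$, it follows that
$\rho(K)-\rho_0\leq10d\lambda^2A+320\pi d\,\rho_0/\lambda$.
Choose $\lambda=\max\{320\pi d,(\rho_0/A)^{1/3}\}$. \eop

\section{Bose condensation}

We begin with the consequences that hold at every coupling.
They follow at once from Theorem~\ref{ir}, using $\rho_0\leq\rho(K)\leq\rho$ and $\Delta\leq2U\rho$.

\begin{corollary}
Fix $t,U>0$, and let $L\to\infty$ with bounded density.

(i) $\rho(K)-\rho_0\to0$ as $K\to0$, uniformly in $L$.
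The generalized condensate density thus equals the zero-mode density, and types II and III do not occur.

(ii) There is a constant $C_*$, depending only on $d$, such that if $\rho(K)\geq C_*A$ for one value of $K$, then $\rho_0\geq\rho(K)/2$.

(iii) If $\rho_0\to0$, then $\limsup\rho(K)\leq C\limsup\,(U\rho/t+K^2)K^{d-2}$ for every $K>0$.
\end{corollary}

The condition in (ii) is also necessary for BC, since $A\to0$ as $K\to0$.
Part (iii) says that, without a condensate, $\av{a_x^\dag a_0}$ decays on average at least as fast as $|x|^{2-d}$.
We now verify the criterion at both ends of the range of couplings.

\begin{theorem}
\label{weak}
For all $t,U>0$, $N\geq1$ and even $L\geq4$,
\begin{equation}
\frac{\rho_0}\rho\geq1-C\Bigl[\Bigl(\frac Ut\Bigr)^d\min(\rho,1)^{d-2}\Bigr]^{1/(d+6)}.
\end{equation}
\end{theorem}

So there is BC at all densities once $U/t$ is below a constant depending only on $d$, and at every $U$ once the density is low enough.

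\emph{Proof.}
Put $\bar\rho=\min(\rho,1)$ and $\eta=[(U/t)^d\bar\rho^{\,d-2}]^{1/(d+6)}$.
We may assume $\eta\leq1$.
The trial state $(b_0^\dag)^N\Omega$ gives $E_N\leq\frac U2\rho^2V$.
The interaction energy is at least $\frac U2\max(0,\rho^2-\rho)V$.
Hence $\av T\leq\frac U2\rho\bar\rho V$.
For $K^2=U\bar\rho/(t\eta)$ this gives
\[
\rho-\rho(K)\leq\frac{\pi^2\av T}{4tK^2V}\leq2\eta\rho,\qquad
A\leq\frac{3U\rho}{t\eta}K^{d-2}=3\eta^3\rho .
\]
Theorem~\ref{ir} now yields $\rho-\rho_0\leq C\eta\rho$. \eop

\begin{theorem}
\label{strong}
For every integer $\nu\geq0$ there is $\delta=\delta(\nu,d)>0$ such that
\[
\rho_0\geq\frac{\nu+1}{25}\qquad\text{whenever}\qquad
\frac tU\leq\delta,\quad\Bigl|\rho-\nu-\frac12\Bigr|\leq\delta,\quad L\geq\frac1\delta .
\]
\end{theorem}

The window of densities does not shrink as $U\to\infty$.
For $\nu=0$ this limit gives the hard-core gas on an interval around half filling.

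\emph{Proof.}
Set $t=1$, and assume $U\geq1$ and $|\rho-\nu-\frac12|\leq\frac14$.
In this proof $C$ may also depend on $\nu$.
Up to a constant, $H=T'+U\mathcal V$, where
\[
\mathcal V=\frac12\sum_x(n_x-\nu)(n_x-\nu-1)\geq0,\qquad
T'=T-\mu'\hat N,\qquad\mu'=\mu-\nu U .
\]
The lowest energy of $T+U\mathcal V$ is convex in the particle number, and $\mu'$ is a subgradient at $N$.
For particle numbers between $\nu V$ and $(\nu+1)V$ this energy lies in $[0,2d(\nu+1)V]$, as one sees by taking a configuration with all $n_x\in\{\nu,\nu+1\}$.
Consequently
\begin{equation}
\label{apr}
|\mu'|\leq C,\qquad\av{\mathcal V}\leq CV/U,\qquad\av{n_x^2}\leq C .
\end{equation}

\emph{Step 1: an infrared bound uniform in $U$.}
We remove the high-energy part of $a_x$, as in the first order of a Schrieffer--Wolff transformation \cite{SW}.
On the site $x$ let
\[
\tilde a_x=\sqrt{\nu+1}\,|\nu\rangle\langle\nu+1|,\qquad
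z_x=\sum_{n\geq1,\ n\neq\nu+1}\frac{\sqrt n}{n-\nu-1}\,|n-1\rangle\langle n| .
\]
Then $[\mathcal V,\tilde a_x]=0$ and $[\mathcal V,z_x]=\tilde a_x-a_x$.
Put $B_x=a_x+U^{-1}[H,z_x]$, so that
\begin{align*}
B_x&=\tilde a_x+U^{-1}[T',z_x],\\
[H,B_x]&=[T',\tilde a_x]+U^{-1}[T',[T',z_x]]+[\mathcal V,[T',z_x]].
\end{align*}

Say that an operator has order $k$ if it acts on boundedly many sites near $x$, changes their occupation numbers by bounded amounts, and has matrix elements $O((1+\sum n_y)^k)$.
The sum is over those sites, and the bounds are uniform in $U$ and $L$.
A commutator with $T'$ or $\mathcal V$ raises the order by at most one, and $z_x$ has order $-\frac12$.
So $B_x$ and $U^{-1}[H,z_x]$ have order $\frac12$, and $[H,B_x]$ has order $\frac32$.
The operators $[B_y^\dag,[H,B_x]]$ and $U^{-1}[z_y^\dag,[H,z_x]]$ therefore have order at most $2$.
They vanish unless $y$ is near $x$, and their expectations are bounded by (\ref{apr}) and the Schwarz inequality.
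Define $B_p$ and $z_p$ by the same Fourier transform as $b_p$.
Then (\ref{dc}) gives
\[
\av{B_p\Psi,HB_p\Psi}\leq C,\qquad\av{z_p\Psi,Hz_p\Psi}\leq CU .
\]

Split $G_p(0)-G_p(\tau)=\av{b_p\Psi,(1-e^{-\tau H})b_p\Psi}$ according to the spectrum of $H$.
The part $H>U$ contributes at most $c_p/U\leq C$.
On the part $H\leq U$ we use $b_p\Psi=B_p\Psi-U^{-1}Hz_p\Psi$ and $H^2\leq UH$.
This part contributes at most
\[
2\tau\av{B_p\Psi,HB_p\Psi}+2U^{-1}\av{z_p\Psi,Hz_p\Psi}\leq C(1+\tau).
\]
Thus (\ref{hyp}) holds with $\kappa=C$ for $K\leq1$, and the proof of Theorem~\ref{ir} gives
\begin{equation}
\label{unif}
\rho(K)-\rho_0\leq CK^{(d-2)/3},\qquad0<K\leq1 .
\end{equation}

\emph{Step 2: reduction to spins.}
If the theorem is false, there is a sequence with $U\to\infty$, $L\to\infty$, $\rho\to\nu+\frac12$ and $\rho_0<(\nu+1)/25$.
Identify $|\nu+1\rangle$ and $|\nu\rangle$ with the up and down states of a spin $\frac12$.
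At each site, measure whether $n_x\in\{\nu,\nu+1\}$, and reset the site to down if it is not.
This turns $\Psi$ into a spin state $\av\cdot_s$, invariant under the lattice symmetries and under rotations about the third spin axis.
By (\ref{apr}), a given site is reset with probability $O(1/U)$.
So for $x\neq y$,
\begin{equation}
\label{spin}
\av{a_x^\dag a_y}=\av{\tilde a_x^\dag\tilde a_y}+O(U^{-1/2})
=2(\nu+1)\av{S_x^1S_y^1}_s+O(U^{-1/2}).
\end{equation}

Let $H_{XY}=-\sum_{\av{xy}}(S_x^1S_y^1+S_x^2S_y^2)$, with lowest eigenvalue $E_{XY}$.
The normalized projection on its ground space has mean density $\nu+\frac12$ and $\mathcal V=0$.
Using it as a trial state for $H$ gives
\[
\av{T'}\leq(2d-\mu')(\nu+\tfrac12)V+2(\nu+1)E_{XY}.
\]
By (\ref{spin}), the left side is $(2d-\mu')\rho V+2(\nu+1)\av{H_{XY}}_s+o(V)$.
Hence
\begin{equation}
\label{near}
\av{H_{XY}}_s\leq E_{XY}+o(V).
\end{equation}

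Pass to a subsequence along which $\av{S_x^1S_0^1}_s\to\int e^{ipx}\,d\sigma(p)$ for all $x$, with a positive measure $\sigma$.
By (\ref{spin}), the momentum distribution of $\Psi$ converges weakly to $2(\nu+1)\sigma$ plus a multiple of Lebesgue measure.
Letting $K\to0$ in (\ref{unif}), we get
\begin{equation}
\label{atom}
\liminf\rho_0\geq2(\nu+1)\,\sigma(\{0\}).
\end{equation}
It remains to show that $\sigma(\{0\})>1/50$.

\emph{Step 3: order in states of nearly minimal energy.}
We use the Gaussian domination of \cite{DLS,KLS} for the XY model.
It states that, for even $L$ and every real function $h$ on $\Lambda$,
\begin{equation}
\label{gd}
H_{XY}-\sum_{\av{xy}}(h_x-h_y)(S_x^1-S_y^1)+\frac12\sum_{\av{xy}}(h_x-h_y)^2\geq E_{XY}.
\end{equation}
This is the only use of reflection positivity in the paper.
Our state is not an exact ground state of $H_{XY}$, so we apply (\ref{gd}) after a weak measurement of the spins $S^1=(S_x^1)_{x\in\Lambda}$.

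Let $w>0$ and $f\geq0$ be even continuous functions of $p$, and let $\hat w,\hat f$ be the convolution matrices on $\Lambda$ with these symbols.
For $\eta>0$ let $\varphi$ be the centered Gaussian density on $\mathbb R^\Lambda$ with covariance $(\eta\hat w)^{-1}$.
Put $\Gamma_\xi=\varphi(\xi-S^1)^{1/2}$, so that $\int\Gamma_\xi^2\,d\xi=1$.
Take $h=\eta\hat f\xi$ in (\ref{gd}), multiply by $\Gamma_\xi$ on both sides, integrate over $\xi$, and evaluate in $\av\cdot_s$.

The map $X\mapsto\int\Gamma_\xi X\Gamma_\xi\,d\xi$ multiplies the matrix element between eigenvalues $\zeta,\zeta'$ of $S^1$ by
$\exp[-\frac\eta8(\zeta-\zeta')\cdot\hat w(\zeta-\zeta')]$.
It therefore fixes $S_x^1S_y^1$, and it multiplies $S_x^2S_y^2\pm S_x^3S_y^3$ by $\exp[-\frac\eta4(\hat w_{xx}\mp\hat w_{xy})]$.
The energy of a bond increases by
\[
\frac\eta4\bigl(\hat w_{xx}\av{S_x^2S_y^2}_s-\hat w_{xy}\av{S_x^3S_y^3}_s\bigr)+O(\eta^2).
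\]
Both expectations are independent of the bond and at most $\frac14$ in modulus.
The terms containing $h$ are Gaussian moments: given $S^1$, the vector $\xi$ has mean $S^1$ and covariance $(\eta\hat w)^{-1}$.

Write $\gamma_p=d^{-1}\sum_i\cos p_i$, so that $\epsilon_p=2d(1-\gamma_p)$, and let $dp$ be normalized Lebesgue measure.
Divide the resulting inequality by $V$ and pass to the limit, using (\ref{near}).
This gives
\[
0\leq\frac{\eta d}{16}\int w(1+|\gamma|)\,dp-\eta\int\epsilon f\,d\sigma
+\frac\eta2\int\frac{\epsilon f^2}w\,dp+O(\eta^2).
\]
Divide by $\eta$ and let $\eta\to0$.
Then let $w$ decrease to $f\sqrt{8\epsilon/(d(1+|\gamma|))}$.
We find
\begin{equation}
\label{kls}
\int\epsilon f\,d\sigma\leq\frac14\int\epsilon f\sqrt{\frac{1+|\gamma|}{1-\gamma}}\,dp .
\end{equation}

We finish with the sum rule of \cite{KLS}.
The fully polarized trial state gives $E_{XY}\leq-dV/4$, so (\ref{near}) implies $\int\gamma\,d\sigma\geq\frac18$.
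In (\ref{kls}) let $\epsilon f$ increase to $\gamma_+=\max(\gamma,0)$ away from $p=0$.
By the Schwarz inequality,
\[
\frac18\leq\sigma(\{0\})+\frac14\Bigl(\int\gamma_+^2\,dp\int\frac{1+\gamma}{1-\gamma}\,dp\Bigr)^{1/2}.
\]
The first integral equals $1/(4d)\leq1/12$.
For $d=3$ the second equals $2W_0-1$, where $W_0=1.516\ldots$ is Watson's integral \cite{Watson}.
For $d>3$ it is no larger, by Jensen's inequality applied to the average over triples of coordinates.
Hence $\sigma(\{0\})\geq\frac18-\frac14\sqrt{2.04/12}>\frac1{50}$.
By (\ref{atom}), this contradicts the choice of the sequence. \eop

\section{Conclusion}

We have proved the infrared bound (\ref{main}) for the ground state of the BH model in $d\geq3$, at every hopping, repulsion and density.
It gives an integrated, zero-temperature answer to the question of \cite{San} about arbitrary $U$ and $t$.
It shows that condensation is always of type I, and it yields BC in the weakly interacting, dilute and strongly interacting regimes of Theorems~\ref{weak} and~\ref{strong}.

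We have not proved the pointwise inequality (\ref{duh}), and we have not treated positive temperatures.
In particular, the estimate of the critical temperature stated in \cite{San} is not established here.
Our constants are not optimized and do not reach the range $U/t\leq12/W_0$ proposed there.

One expects BC at every non-integer density, however strong the repulsion.
By Theorem~\ref{ir}, this is now equivalent to showing that $\rho(K)\geq C_*A$ at a single scale $K$, for all large volumes.

\end{document}
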